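\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\f}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Scalar-flat graphs]{The Bernstein problem for zero scalar curvature in dimensions three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an entire graph over $\R^3$ or $\R^4$ with zero scalar curvature is a cylinder over a plane curve. The same holds for complete stable hypersurfaces of these dimensions whose total mean curvature grows at most cubically.
\end{abstract}
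\maketitle

\section{Introduction}

We study smooth connected hypersurfaces $M^n\subset\R^{n+1}$ whose scalar curvature vanishes,
\begin{equation}\label{eq}
H^2-|A|^2=2\sum_{i<j}\la_i\la_j=0 .
\end{equation}
Here $A$ is the second fundamental form, $\la_1,\dots,\la_n$ are its eigenvalues, and $H=\tr A$. Solutions are the critical points of the total mean curvature $\int_M H$, see \cite{R}. Every cylinder $\gamma\times\R^{n-1}$ over a plane curve $\gamma$ is a solution. The Bernstein problem for \eqref{eq} asks whether an entire graph can be anything else.

The second variation involves
\[
P:=H\,I-A,\qquad Q:=\tr (PA^2).
\]
We call a point \emph{flat} if $A$ has rank at most one there. Let $\Om$ be a component of the set of nonflat points, oriented so that $H>0$. We say that $\Om$ is \emph{stable} if
\begin{equation}\label{stab}
\int_\Om Qf^2\le\int_\Om P(\nabla f,\nabla f)
\end{equation}
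for all Lipschitz $f$ with compact support in $\Om$. We say that $M$ is stable if every such $\Om$ is. When there are no flat points this is the notion introduced in \cite{ACE}.

We solve the Bernstein problem in dimensions $3$ and $4$.

\begin{thm}\label{main}
Let $n\le4$, and suppose that the graph of $u\in C^\infty(\R^n)$ has zero scalar curvature. Then
\[
u(x)=g(a\cdot x)+b\cdot x
\]
for some $a,b\in\R^n$ and some function $g$ of one variable.
\end{thm}

Nothing is assumed about the growth of $u$, the sign of $H$, or the ellipticity of the equation.

For $n=2$ the theorem is contained in the cylinder theorem of Hartman and Nirenberg \cite{HN}: a complete flat hypersurface of $\R^{n+1}$ is a cylinder over a plane curve. For $n=3$, Alencar, do Carmo and Elbert \cite{ACE} asked whether there is a complete stable solution of \eqref{eq} without flat points. Alencar, Santos and Zhou \cite{ASZ} ruled this out when $\int_M|A|^3<\infty$. Silva Neto \cite{SN} ruled it out for entire graphs, and for hypersurfaces of polynomial volume growth, under the hypothesis
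\begin{equation}\label{pinch}
Q\ge cH^3,\qquad c>0,
\end{equation}
which amounts to uniform ellipticity. Related results are in \cite{ACS}. As far as we know, the Bernstein problem without such a hypothesis was open for both $n=3$ and $n=4$.

Chern \cite{C} observed that an entire graph cannot have constant positive scalar curvature. So Theorem \ref{main} classifies the entire graphs of constant nonnegative scalar curvature for $n\le4$. Its proof also gives the following result for immersed hypersurfaces.

\begin{thm}\label{st}
Let $n\le4$ and let $M$ be a complete stable solution of \eqref{eq}. If the geodesic balls about some point satisfy
\[
\int_{B_R}|H|\le CR^3\qquad\mbox{for all }R\ge1,
\]
then $M$ is a cylinder over a plane curve.
\end{thm}

In particular the question of \cite{ACE} has a negative answer for entire graphs, and for hypersurfaces with bounded mean curvature and cubic volume growth. We do not answer that question in general, and we do not treat $n\ge5$. The work of Barbosa and do Carmo \cite{BC} on the instability of cones for $n\le7$ suggests that Theorem \ref{main} persists in a few more dimensions.

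Our proof rests on the idea that Jerison and Savin \cite{JS} introduced for one-phase cones in $\R^4$. In the argument of Simons \cite{S}, the norm of the second derivatives can be replaced by another symmetric function of the eigenvalues, chosen to repair the term that the norm fails to control. In \cite{JS}, and in the adaptation to capillary cones in \cite{PTV}, this is a boundary term. For us it is the cutoff term, since \eqref{eq} degenerates at the flat points. We use
\[
w=(Q/H)^{1/2},
\]
which discounts the largest principal curvature, and we derive from it an integral estimate in the manner of Schoen, Simon and Yau \cite{SSY}. The differential inequality in \cite{JS} comes from convexity. Ours does not, and it involves a vector field other than $P\nabla w$.

Section \ref{s2} contains the linearized equation and a criterion for flatness. In Section \ref{s3} we bound the total mean curvature of a graph, which already settles the case $n=3$. In Section \ref{s4} we prove the differential inequality for $w$ and deduce both theorems.

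\section{Preliminaries and stability}\label{s2}

The identities in the first two subsections are standard, see \cite{R,CY,ACE}.

\subsection{Flat and nonflat points}
Let $N$ be the unit normal and $A=\nabla N$. By \eqref{eq}, $|H|=|A|$. Assume $H\ge0$. The eigenvalues of $P$ are
\[
p_i=H-\la_i\in[0,2H],
\]
and
\begin{equation}\label{Q}
Q=\sum_i p_i\la_i^2=H^3-\tr A^3=-3\sum_{i<j<k}\la_i\la_j\la_k,\qquad 0\le Q\le2H^3.
\end{equation}
If some $p_i$ vanishes, then $\la_i=|A|$ and the point is flat. Hence $P>0$ and $Q>0$ at nonflat points, while $Q=0$ at flat points.

\subsection{The linearized equation}
By the Codazzi equation $A_{ijk}:=\nabla_kA_{ij}$ is symmetric in all three indices, so $\dv P=0$. Set
\[
Lf:=\dv(P\nabla f)=\sum_{i,j}P_{ij}\nabla_i\nabla_jf .
\]
Differentiating \eqref{eq} once and twice gives
\begin{equation}\label{d1}
\sum_{i,j}P_{ij}A_{ijk}=0,\qquad
\sum_{i,j}P_{ij}\nabla_k\nabla_lA_{ij}=\sum_{i,j}A_{ijk}A_{ijl}-H_kH_l .
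\end{equation}
Since $\tr(PA)=0$, the position vector $X$ and the normal satisfy
\begin{equation}\label{jac}
LX=0,\qquad LN+QN=0 .
\end{equation}
Simons's commutation formula reads
\[
\nabla_{(i}\nabla_{j)}A_{kl}-\nabla_{(k}\nabla_{l)}A_{ij}=A_{ij}(A^2)_{kl}-A_{kl}(A^2)_{ij}.
\]
Contracting it with $P_{ij}$ and using \eqref{d1}, we find
\begin{equation}\label{sim}
LA_{kl}+QA_{kl}=\sum_{i,j}A_{ijk}A_{ijl}-H_kH_l .
\end{equation}

Every graph is stable. Indeed $\f=|N\cdot e_{n+1}|$ is a positive solution of $L\f+Q\f=0$, so
\begin{equation}\label{gs}
\int Qf^2=\int P\big(\nabla(f^2/\f),\nabla\f\big)\le\int P(\nabla f,\nabla f).
\end{equation}

\subsection{A criterion for flatness}
Let $\Om$ be a component of the nonflat set, with $H>0$, and let $w=(Q/H)^{1/2}$. By \eqref{Q}, both $Q$ and $w$ tend to $0$ at $\p\Om$. We write $|Y|_P^2=P(Y,Y)$.

\begin{prop}\label{crit}
Suppose that $\Om$ is stable and that, for some $\delta>0$,
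\begin{equation}\label{key}
\dv\big(w\,P\nabla\log Q\big)+3Qw\ge\Big(\frac34+\delta\Big)\frac{|\nabla w|_P^2}{w}+\delta\,w\,|\nabla\log Q|_P^2\qquad\mbox{in }\Om.
\end{equation}
Then every Lipschitz $\eta\ge0$ with compact support in $M$ satisfies
\begin{equation}\label{L3}
\int_\Om Hw^3\eta^3\le C(\delta)\int_\Om H|\nabla\eta|^3 .
\end{equation}
\end{prop}

\begin{proof}
Put
\[
I=\int_\Om\frac{|\nabla w|_P^2}{w}\,\eta^2,\qquad J=\int_\Om Qw\,\eta^2,\qquad E=\int_\Om w\,|\nabla\eta|_P^2 .
\]
The last two integrals are finite. Let $\chi_\eps(s)=(1-\eps/s)^+$. The function $\eta^2\chi_\eps(Q)$ has compact support in $\Om$. We multiply \eqref{key} by it and integrate by parts. Since $\chi_\eps'\ge0$, the divergence term contributes at most
\[
-2\int_\Om\chi_\eps(Q)\,\eta\,w\,P(\nabla\log Q,\nabla\eta)\le\delta\int_\Om\chi_\eps(Q)\,\eta^2w\,|\nabla\log Q|_P^2+\frac E\delta .
\]
The first term on the right cancels the last term of \eqref{key}. Letting $\eps\to0$ we obtain
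\[
\Big(\frac34+\delta\Big)I\le3J+\frac E\delta ,
\]
and in particular $I<\infty$.

Next we take $f=(\sqrt w-\eps)^+\eta$ in \eqref{stab} and let $\eps\to0$. With Young's inequality this gives
\[
3J\le\Big(\frac34+\frac\delta2\Big)I+C(\delta)E .
\]
The two inequalities imply $I+J\le C(\delta)E$. As $Q=Hw^2$ and $P\le2H$, it follows that
\[
\int_\Om Hw^3\eta^2\le C(\delta)\int_\Om Hw\,|\nabla\eta|^2 .
\]
Now replace $\eta$ by $\eta^{3/2}$ and apply H\"older's inequality with the weight $H$.
\end{proof}

We will combine \eqref{L3} with the usual logarithmic cutoff.

\begin{lem}\label{log}
Let $r\ge0$ be a proper $1$-Lipschitz function on $M$, let $D\subset M$ be open, and let $q>1$. If $\int_{D\cap\{r\le R\}}|H|\le CR^q$ for all $R\ge1$, then there are compactly supported Lipschitz functions $0\le\eta_R\le1$, equal to $1$ on $\{r\le R\}$, such that
\[
\int_D|H|\,|\nabla\eta_R|^q\to0\qquad\mbox{as }R\to\infty.
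\]
\end{lem}

\begin{proof}
Take $\eta_R=2-\log r/\log R$ on $\{R\le r\le R^2\}$. This set is covered by $O(\log R)$ dyadic shells, and each contributes $O((\log R)^{-q})$.
\end{proof}

\section{The case $w=1$}\label{s3}

In this section we test stability with a cutoff function alone. What is needed is the growth rate of the total mean curvature.

\subsection{The growth estimate}
A bound of order $R^n$ for graphs appears in \cite{ASZ}. We need the scale-invariant order $R^{n-1}$. The example $u=\sin x_1$ shows that this can only hold on one component of $\{H\ne0\}$ at a time.

We use the following elementary fact. If a locally Lipschitz function $F$ vanishes on the boundary of an open set $D$, then $\mathbf 1_DF$ is locally Lipschitz, with gradient $\mathbf 1_D\nabla F$ almost everywhere.

\begin{prop}\label{gr}
Let $M$ be an entire graph over $\R^n$ that satisfies \eqref{eq}, and let $D\subset M$ be a component of $\{H\neq0\}$. Then
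\[
\int_{D\cap\{|X|\le R\}}|H|\le C(n)R^{n-1}\qquad\mbox{for all }R>0.
\]
\end{prop}

\begin{proof}
Let $M$ be the graph of $u$, with upward normal $N$. We identify $D$ with its projection to $\R^n$. After replacing $u$ by $-u$ if necessary, $H>0$ in $D$.

First we flatten the graph outside $D$. On $\p D$ we have $|A|=|H|=0$, hence $u_{ij}=0$. So $\mathbf 1_Du_{ij}$ is locally Lipschitz, and its derivatives $\mathbf 1_Du_{ijk}$ are symmetric in $i,j,k$. Therefore $\mathbf 1_Du_{ij}=v_{ij}$ for some $v\in C^{2,1}_{loc}(\R^n)$. Since $D$ is connected, we can add an affine function to $v$ so that $v=u$ in $D$.

From now on we work on the graph $M'$ of $v$, on which $A=0$ outside $D$. Since $H=-\dv\big(\nabla v/\sqrt{1+|\nabla v|^2}\big)\ge0$, the divergence theorem in $\R^n$ gives
\begin{equation}\label{hdx}
\int_{|x|\le2R}H\,dx\le CR^{n-1}.
\end{equation}

Let $e=e_{n+1}$ and $\f=N\cdot e$. Then $\nabla\f=Ae^T$, and $\f$ times the volume element of $M'$ is $dx$. The field $Pe^T=He^T-\nabla\f$ is locally Lipschitz, and it is divergence free by \eqref{jac}. Let $\psi$ be a smooth function on $\R^{n+1}$ that vanishes for $|x|\ge2R$. Then
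\[
0=\int_{M'}Pe^T\cdot\nabla\psi=\int_{M'}\big(H\,\p_e\psi-H\f\,\p_N\psi+\f\,\triangle_{M'}\psi\big).
\]
We have $\triangle_{M'}\psi=\tr_{TM'}D^2\psi-H\p_N\psi$, and so
\begin{equation}\label{id}
\int_{M'}H\,\p_e\psi=\int_{|x|\le2R}\big(2H\,\p_N\psi-\tr_{TM'}D^2\psi\big)\,dx .
\end{equation}

Choose $\psi=R\,\zeta(x/R)\,h(x_{n+1}/R)$. Here $\zeta\ge0$ is a fixed smooth function supported in the ball of radius $2$ and equal to $1$ on the unit ball, and $h$ is a fixed smooth function such that $h'\ge0$ has compact support and equals $1$ on $[-1,1]$. Then $|D\psi|\le C$ and $|D^2\psi|\le C/R$. Also $\p_e\psi\ge0$, and $\p_e\psi=1$ where $|X|\le R$. The claim follows from \eqref{hdx} and \eqref{id}.
\end{proof}

\subsection{Dimension three}

\begin{cor}
An entire graph over $\R^3$ with zero scalar curvature is flat.
\end{cor}

\begin{proof}
Let $D$ be a component of $\{H\ne0\}$, oriented so that $H>0$. Since $P=0$ on $\p D$, the integration by parts in \eqref{gs} is valid on $D$ for every Lipschitz $f$ with compact support in $M$. Thus
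\[
\int_DQ\,\eta_R^2\le2\int_DH|\nabla\eta_R|^2 .
\]
The right side tends to $0$ by Proposition \ref{gr} and Lemma \ref{log} with $q=2$. Hence $Q=0$ in $D$.
\end{proof}

When $n=4$ the total mean curvature may grow like $R^3$, and the test function has to include a power of the curvature. The classical choice is a power of $|A|=H$. It is a natural one, because the trace of \eqref{sim} is the identity of Cheng and Yau \cite{CY},
\[
LH+QH=|\nabla A|^2-|\nabla H|^2\ge0.
\]
However, the test function $H^\alpha\eta$ leads to an estimate of the form
\[
\int QH^{2\alpha}\eta^2\le C\int H^{1+2\alpha}|\nabla\eta|^2 .
\]
Without \eqref{pinch} the right side cannot be absorbed by the left: near a cylinder $Q$ is arbitrarily small while $H$ is of order one. So we look for a function of the eigenvalues that vanishes on cylinders.

\section{The case $w^2=Q/H$}\label{s4}

If $\la_1$ is the largest eigenvalue, then $w^2$ is comparable to $\la_2^2+\dots+\la_n^2$. We show that in low dimensions this function satisfies the hypothesis of Proposition \ref{crit}.

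\begin{thm}\label{int}
There is a universal $\delta>0$ such that \eqref{key} holds at every nonflat point of a solution of \eqref{eq} with $n\le4$.
\end{thm}

The statement is local, and it is unchanged if we replace $M$ by $M\times\R$. So we assume $n=4$.

\subsection{Functions of the eigenvalues}
Let $F(A)=f(\la_1,\dots,\la_n)$, with $f$ smooth and symmetric. Fix a point and an orthonormal frame in which $A$ is diagonal there. We combine \eqref{sim}, as in \cite[Section 4.1]{JS}, with the formula for the second derivatives of $F$. This gives
\begin{align*}
LF={}&\sum_kf_{\la_k}\Big(\sum_{i,j}A_{ijk}^2-H_k^2-Q\la_k\Big)\\
&+\sum_kp_k\Big(\sum_{i,j}f_{\la_i\la_j}A_{iik}A_{jjk}+\sum_{i\ne j}\frac{f_{\la_i}-f_{\la_j}}{\la_i-\la_j}A_{ijk}^2\Big).
\end{align*}
For $F=Q=H^3-\tr A^3$ we have
\[
f_{\la_k}=3p_k(H+\la_k),\qquad f_{\la_i\la_j}=6H-6\la_i\delta_{ij},\qquad \frac{f_{\la_i}-f_{\la_j}}{\la_i-\la_j}=-3(\la_i+\la_j).
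\]
Therefore
\begin{equation}\label{LQ}
\frac13\,LQ+Q^2=\sum_kp_k^2H_k^2+\sum_{i,j,k}p_k(p_i+p_j-p_k)A_{ijk}^2 .
\end{equation}

Suppose $i,j,k$ are distinct, and let $l$ be the fourth index. Since $\sum p_m=3H$ and $\sum p_m^2=3H^2$, the six terms of \eqref{LQ} that contain $A_{ijk}^2$ have total coefficient
\[
2(p_i+p_j+p_k)^2-4(p_i^2+p_j^2+p_k^2)=6\la_l^2\ge0 .
\]
We discard these terms. We group the others according to the direction $k$ in $A_{iik}$, and get
\begin{equation}\label{LQ2}
L\log Q+3Q\ge\sum_kp_k\Big(\frac{3B_k}{Q}-\frac{Q_k^2}{Q^2}\Big),
\end{equation}
where
\[
B_k:=p_k\big(H_k^2+A_{kkk}^2\big)+\sum_{i\ne k}(4p_i-p_k)A_{iik}^2 .
\]
It suffices to treat one direction at a time.

\begin{prop}\label{alg}
There is a universal $\delta>0$ such that, for each $k$, the quantities $V=Q_k/Q$ and $W=w_k/w$ satisfy
\[
\Phi:=\frac{3B_k}{Q}-V^2+VW-\frac34W^2\ge\delta\,(V^2+W^2).
\]
\end{prop}

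Indeed, multiplying this by $wp_k$, summing over $k$ and using \eqref{LQ2} gives \eqref{key}. We prove Proposition \ref{alg} in the next two subsections.

\subsection{A sum of squares}
The eigenvalues are not ordered, so we may take $k=4$. Set $\xi_i=A_{ii4}$. By \eqref{d1}, $\sum p_i\xi_i=0$, which says that $\xi$ is tangent to the cone in $\R^4$ defined by \eqref{eq}. A dot will denote the derivative of a function of $\la$ in the direction $\xi$. Thus $H_4=\dot H$, $Q_4=\dot Q$ and $w_4=\dot w$.

From now on sums run over $i=1,2,3$, and vectors belong to $\R^3$. For a vector $b$ we write $\Sigma b$ for the sum of its entries and $b^\circ$ for its projection onto $(1,1,1)^\perp$. Along with the Euclidean product we use
\[
\langle b,c\rangle:=b\cdot c+(\Sigma b)(\Sigma c)=b^\circ\cdot c^\circ+\frac43(\Sigma b)(\Sigma c),\qquad\|b\|^2:=\langle b,b\rangle .
\]
Let
\[
p:=p_4=\la_1+\la_2+\la_3>0,\qquad \ka:=(\la_2\la_3,\,\la_1\la_3,\,\la_1\la_2),\qquad\sigma:=\Sigma\ka,\qquad\pi:=\la_1\la_2\la_3 .
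\]
Then $|\ka|^2=\sigma^2-2p\pi$. On the cone \eqref{eq} we have, by \eqref{Q},
\begin{equation}\label{par}
\la_4=-\frac\sigma p,\qquad H=p-\frac\sigma p,\qquad Q=\frac{3(\sigma^2-p\pi)}{p}=\frac{3p}2\,\Big\|\frac\ka p\Big\|^2 .
\end{equation}
In particular $\ka\ne0$.

Multiplying $\la$ and $\xi$ by the same positive constant does not change $\Phi$, $V$ or $W$. So we normalize $p=1$ at our point. Define
\[
t:=\dot p,\qquad\tau:=\dot\ka-t\ka,\qquad s:=\Sigma\tau=\dot\sigma-t\sigma .
\]
Note that $\tau$ is the derivative of $\ka/p$. By \eqref{par}, $H=1-\sigma$, $\xi_4=-s$ and $\dot H=t-s$.

We claim that
\begin{equation}\label{sos}
B_4=\|\dot\ka\|^2+2|\tau|^2 .
\end{equation}
Since $t-\dot\sigma=\sum\la_i\xi_i$, the left side equals
\[
2s^2-\dot\sigma^2+\Big[\Big(\sum\la_i\xi_i\Big)^2+2\sigma t^2+\sum(4p_i-1)\xi_i^2\Big].
\]
Since $\ka\cdot\dot\ka=\sigma\dot\sigma-t\pi-\sum\ka_i\xi_i$, the right side equals
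\[
2s^2-\dot\sigma^2+\Big[3|\dot\ka|^2+4t\sum\ka_i\xi_i\Big].
\]
We compare the two brackets, using
\[
t=\sum\xi_i,\qquad 2\sigma-1=-\sum\la_i^2,\qquad p_1=\la_2^2+\la_2\la_3+\la_3^2 .
\]
In both, the coefficient of $\xi_1^2$ is $3\la_2^2+4\la_2\la_3+3\la_3^2$ and the coefficient of $\xi_1\xi_2$ is $2\la_1\la_2+4\sigma$. By symmetry this proves \eqref{sos}.

Next we decompose
\[
\tau=y\ka+\tau^\perp,\qquad\langle\tau^\perp,\ka\rangle=0,
\]
and set
\begin{equation}\label{def}
G:=3\,\frac{\|\tau^\perp\|^2+|\tau^\circ|^2}{\|\ka\|^2},\qquad z:=\frac{s-\sigma t}{2H},\qquad T:=t+\frac{y+z}2 .
\end{equation}
Then $\dot H/H=t-2z$, and by \eqref{par}
\[
V=t+2y,\qquad W=y+z .
\]
We insert $\dot\ka=\tau+t\ka$ in \eqref{sos} and use $\|\tau\|^2+2|\tau|^2=\frac32(\|\tau\|^2+|\tau^\circ|^2)$. This gives
\[
\frac{3B_4}Q=\frac{2B_4}{\|\ka\|^2}=2t^2+4ty+3y^2+G .
\]
Hence $\Phi=t^2-y^2+G+(t+2y)W-\frac34W^2$, that is,
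\begin{equation}\label{Phi}
\Phi=T^2+G-z^2 .
\end{equation}

\subsection{The remaining term}
We show that, with universal constants $\theta<1$ and $C$,
\begin{equation}\label{goal}
z^2\le\theta\,(T^2+G),\qquad y^2\le C\,(T^2+G).
\end{equation}
Since $V$ and $W$ are fixed linear combinations of $T$, $y$ and $z$, Proposition \ref{alg} follows from \eqref{Phi} and \eqref{goal}.

The relevant parameters are
\[
\rho:=\sqrt{1-3\sigma}\qquad\mbox{and}\qquad a:=|\ka^\circ| .
\]
Let $d_i=\la_i-\frac13$ and $d^2=(d_1^2,d_2^2,d_3^2)$. Then $|d|^2=\frac23\rho^2$. From $\ka_i=\la_i^2-\la_i+\sigma$ we get $\ka^\circ=(d^2)^\circ-\frac13d$. From $\sum d_i^4=\frac12|d|^4$ we get $|(d^2)^\circ|=\frac13\rho|d|$. By the triangle inequality,
\begin{equation}\label{a}
\frac2{27}\,\rho^2(1-\rho)^2\le a^2\le\frac2{27}\,\rho^2(1+\rho)^2 .
\end{equation}

Put $s'=\Sigma\tau^\perp=s-\sigma y$. We eliminate $t$ from the definitions of $z$ and $T$, and use $2H-\sigma/2=(7+5\rho^2)/6$. The result is
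\begin{equation}\label{z}
\frac{7+5\rho^2}6\,z=\frac32\,\sigma y+s'-\sigma T .
\end{equation}

Suppose for the moment that $a>0$. The relation $\langle\tau^\perp,\ka\rangle=0$ says that $\ka^\circ\cdot(\tau^\perp)^\circ=-\frac43\sigma s'$. It implies $\|\tau^\perp\|^2\ge\frac43s'^2\|\ka\|^2/a^2$, and so
\begin{equation}\label{y}
y=\frac{\ka^\circ\cdot\tau^\circ+\frac43\sigma s'}{a^2},\qquad G\ge\frac{4s'^2}{a^2}+\frac{3|\tau^\circ|^2}{a^2+\frac43\sigma^2}.
\end{equation}
The right side of \eqref{z} is thus bounded in absolute value by
\[
\frac{3|\sigma|}{2a}\,|\tau^\circ|+\Big(1+\frac{2\sigma^2}{a^2}\Big)|s'|+|\sigma T| .
\]
The Cauchy--Schwarz inequality now gives
\begin{equation}\label{th}
z^2\le\Theta\,(T^2+G),\qquad\Theta:=\frac{99\sigma^2+72\sigma^4/a^2+9a^2}{(7+5\rho^2)^2}.
\end{equation}
If $\rho\ge\frac13$, then \eqref{a} gives $\sigma^2\le\frac32(1+1/\rho)^2a^2\le24a^2$. In that range $a>0$, because $\ka\neq0$, and \eqref{y} gives $y^2\le CG$.

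We distinguish three cases.

\medskip

{\it Case 1:} $\rho^2\ge\frac12$.

The numerator of $\Theta$ is convex in $a^2$, so it is at most the larger of its values at the two ends of the interval \eqref{a}. These values are
\[
m(r)=(1-r^2)^2\Big(11+12\Big(1+\frac1r\Big)^2\Big)+\frac23\,r^2(1-r)^2,\qquad r=\pm\rho .
\]
Expanding, we find
\[
(7+5r^2)^2-m(r)=\Big[\frac13r^2(2r-17)^2+48r-\frac{24}r\Big]+7r^2+50-\frac{12}{r^2}.
\]
The bracket is nonnegative when $r^2\ge\frac12$. For $r>0$ this is because $48r\ge24/r$, and for $r<0$ because its first term exceeds $96r^2\ge48|r|$. Hence
\[
1-\Theta\ge\min_{r=\pm\rho}\Big(1-\frac{m(r)}{(7+5r^2)^2}\Big)>0 .
\]
The middle expression is continuous in $\rho$ and tends to $4/75$ as $\rho\to\infty$. So it has a positive lower bound, and \eqref{goal} holds.

\medskip

{\it Case 2:} $\rho^2\le\frac12$ and $a^2\ge\sigma^2/6$.

The upper bound in \eqref{a} can be written as
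\[
a^2\le\frac23\,\sigma^2\Big(\frac\rho{1-\rho}\Big)^2 .
\]
It gives both $\rho\ge\frac13$ and $a^2\le4\sigma^2$. Therefore
\[
\Theta\le\frac{(99+432+36)\,\sigma^2}{(7+5\rho^2)^2}=63\Big(\frac{1-\rho^2}{7+5\rho^2}\Big)^2\le63\Big(\frac2{17}\Big)^2=\frac{252}{289},
\]
and \eqref{goal} holds.

\medskip

{\it Case 3:} $\rho^2\le\frac12$ and $a^2\le\sigma^2/6$.

Now $\frac16\le\sigma\le\frac13$ and $|\ka|^2=a^2+\sigma^2/3\le\sigma^2/2$. Thus
\[
\pi\ge\frac{\sigma^2}4,\qquad\|\ka\|^2\le\frac32\sigma^2,\qquad\|\tau^\perp\|^2\le\frac{\sigma^2}2\,G .
\]
In this case we use the linear relation between $\tau$ and $t$. Let $c_i=\la_i(1-2\la_i)$. Then $c\cdot\ka=\pi$. Also $c_i\la_j+c_j\la_i=2\pi$ for $i\ne j$, so $c\cdot\dot\ka=2\pi t$ and $c\cdot\tau=\pi t$. It follows that the vector
\[
b:=(1,1,1)-\beta c,\qquad\beta:=\frac\sigma\pi\le\frac4\sigma,
\]
satisfies $b\cdot\ka=0$ and
\[
2Hz=s-\sigma t=b\cdot\tau=b\cdot\tau^\perp .
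\]
By Newton's identities, $\Sigma c=4\sigma-1$ and $|c|^2=(1-2\sigma)(1-4\sigma)+4\pi$. Hence
\[
|b|^2=3+2\beta(1-2\sigma)+\beta^2(1-2\sigma)(1-4\sigma),
\]
and
\[
\frac{\sigma^2|b|^2}{H^2}\le\frac{3\sigma^2+8\sigma(1-2\sigma)+16(1-2\sigma)(1-4\sigma)^+}{(1-\sigma)^2}\le\frac34+2+\frac{128}{25}=\frac{787}{100}.
\]
We conclude that
\[
z^2\le\frac{|b|^2\|\tau^\perp\|^2}{4H^2}\le\frac{787}{800}\,G .
\]
The bound for $y$ follows from \eqref{z}, since $\sigma\ge\frac16$ and $|s'|\le\|\tau^\perp\|$.

\medskip

This establishes \eqref{goal}, and with it Proposition \ref{alg} and Theorem \ref{int}.

\medskip

{\it Proof of Theorem \ref{st}.} Suppose that the nonflat set has a component $\Om$. By Theorem \ref{int} and Proposition \ref{crit}, the estimate \eqref{L3} holds on $\Om$. We apply Lemma \ref{log} with $q=3$ and with $r$ the distance to the center of the balls. This gives $\int_\Om Hw^3=0$, which is impossible. So $M$ is flat, and it is a cylinder by \cite{HN}. \qed

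\medskip

{\it Proof of Theorem \ref{main}.} Suppose again that the nonflat set has a component $\Om$. It is stable by \eqref{gs}, so \eqref{L3} holds. It also lies in a single component of $\{H\ne0\}$, so Proposition \ref{gr} gives
\[
\int_{\Om\cap\{|X|\le R\}}|H|\le CR^3\qquad\mbox{for }R\ge1 .
\]
Lemma \ref{log}, with $q=3$ and $r=|X|$, leads to the same contradiction.

By \cite{HN} the graph is invariant under translations by an $(n-1)$-dimensional subspace of $\R^{n+1}$. This subspace does not contain $e_{n+1}$, so it has the form $\{(x,b\cdot x):a\cdot x=0\}$ with $a\neq0$. Then $u(x)-b\cdot x$ depends only on $a\cdot x$. \qed

\end{document}
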